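\documentclass{amsart}
\usepackage{amssymb, mathrsfs, amsmath}
\usepackage{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ra}{\rightarrow}
\newcommand{\USC}{\mathrm{USC}}
\DeclareMathOperator{\inte}{Int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sect}{Sect}

\begin{document}

\title[Simple manifolds without convex foliations]{Ahlfors-Khas'minskii duality and simple manifolds without convex foliations}
\author{Claude}
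\date{Autonomous unpublished manuscript}

\begin{abstract}
Much of the theory of boundary rigidity and of the geodesic X-ray transform rests on one of two hypotheses: that the manifold is simple, or that it carries a strictly convex function (the foliation condition). For surfaces the first implies the second, and it has been asked whether the same holds in higher dimension. We show that it does not. Every simple metric in dimension $m \ge 3$ has a conformal perturbation, arbitrarily small in $C^{0,\alpha}$, which is still simple and admits no strictly convex function, nor even a strictly $(m-2)$-plurisubharmonic one. Convex foliations issuing from the boundary are confined to an arbitrarily thin collar. We also prove a version of the Ahlfors-Khas'minskii duality, which identifies the foliation condition with a maximum principle for a fully non-linear subequation and describes the largest region that can be foliated. An application to Anosov manifolds is also given.
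\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec_intro}

This paper concerns the existence of strictly convex functions on compact manifolds, a problem that we also relate to a dual maximum principle. We begin with some terminology. Throughout, $(X,g)$ is a smooth, compact, connected Riemannian manifold of dimension $m \ge 2$, with non-empty and strictly convex boundary. The eigenvalues of a symmetric bilinear form $A$ are written $\lambda_1(A) \le \cdots \le \lambda_m(A)$. A $C^2$ function $f$ is \emph{strictly $k$-plurisubharmonic} if
$$
\lambda_1(\nabla^2 f) + \cdots + \lambda_k(\nabla^2 f) > 0,
$$
that is, if $\nabla^2 f$ has positive trace on each $k$-plane. For $k=1$ we say that $f$ is \emph{strictly convex}. The requirement becomes weaker as $k$ grows. We shall compare the following two notions, for which we refer to \cite{PSU} and \cite{PSUZ}.

\begin{definition}
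$X$ is \emph{simple} if it is non-trapping (each maximal geodesic has finite length) and no geodesic contains a pair of conjugate points.
\end{definition}

\begin{definition}
An open set $U \subset X$ satisfies the \emph{foliation condition} if there is a strictly convex $f \in C^\infty(U)$ such that $\{f \ge c\}$ is compact for each $c > \inf_U f$. For $U=X$, this just means that $X$ carries a smooth, strictly convex function.
\end{definition}

Simplicity is the classical hypothesis in geometric inverse problems. R. Michel \cite{michel} conjectured that a simple manifold is determined, up to isometry, by the distances between its boundary points, and L. Pestov and G. Uhlmann \cite{PU} proved this for $m=2$. The foliation condition came to the fore with the work of G. Uhlmann and A. Vasy \cite{UV}. For $m \ge 3$, they inverted the X-ray transform near a strictly convex boundary point, and then recovered a function layer by layer along a convex foliation. In the hands of P. Stefanov, Uhlmann and Vasy \cite{SUV1,SUV2}, the method gave lens rigidity under the foliation condition. On a simple manifold, lens data and boundary distances carry the same information. Michel's conjecture would therefore be a corollary of \cite{SUV2} if the next question had a positive answer.

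\begin{question}\label{que_main}
Does every simple manifold of dimension $m \ge 3$ satisfy the foliation condition?
\end{question}

For this question and its background, see \cite[Sec. 2]{PSUZ} and \cite{IM, PSU}. The main positive results we are aware of are the following.
\begin{itemize}
\item[-] By the work of S. Betel\'u, R. Gulliver and W. Littman \cite{BGL}, based on the curve shortening flow, a surface $X$ with no closed geodesics has a strictly convex function. In particular, so does each simple surface.
\item[-] In any dimension, a strictly convex function exists if $X$ is simply connected and has no focal points, or if $X$ has non-negative sectional curvature, see \cite[Sec. 2]{PSUZ}.
\end{itemize}
In the opposite direction, Gulliver's examples \cite{gulliver} show that distance functions may fail to be convex in the absence of conjugate points. Also, W.S. Kendall \cite{kendall} found a domain with unique connecting geodesics whose square has no non-negative convex function vanishing just on the diagonal. Neither phenomenon rules out strictly convex functions, and to the best of our knowledge Question \ref{que_main} has remained open. We answer it in the negative, in every dimension $m \ge 3$ and in the conformal class of every simple metric.

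\subsection*{The dual problem}
L. Mari and L.F. Pessoa \cite{MP}, building on \cite{valtorta, MV}, discovered a duality for a wide class of subequations $F$ on non-compact manifolds. Certain $F$-subharmonic exhaustions, the Khas'minskii potentials, exist exactly when the Dirichlet dual $\widetilde F$ obeys a maximum principle, the Ahlfors property. We apply their idea to
\begin{equation}\label{def_F}
F \doteq \big\{\lambda_1(A) \ge 0\big\}, \qquad \text{whose dual is} \qquad \widetilde F = \big\{\lambda_m(A) \ge 0\big\},
\end{equation}
with strictly convex functions in the role of the potentials. Subharmonicity is meant in the viscosity sense, see Section \ref{sec_prelim}.

\begin{definition}
$\widetilde F$ has the \emph{Ahlfors property} on $X$ if $\max_X v = \max_{\partial X} v$ for each $v \in \USC(X)$ which is $\widetilde F$-subharmonic on $\inte X$.
\end{definition}

\begin{definition}
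A compact, possibly empty set $Z \subset \inte X$ is \emph{saddle} if $\lambda_1(\nabla^2 f(z)) \le 0$ whenever $f$ is $C^2$ near $z \in Z$ and $f_{|Z}$ has a local maximum at $z$.
\end{definition}

\begin{theorem}\label{teo_duality}
There is a largest saddle set $Z_X \subset \inte X$, and $X \backslash Z_X$ is the largest open set that satisfies the foliation condition. Moreover, the following are equivalent:
\begin{itemize}
\item[(1)] $X$ carries a smooth, strictly convex function;
\item[(2)] $\widetilde F$ has the Ahlfors property on $X$;
\item[(3)] $Z_X = \emptyset$.
\end{itemize}
\end{theorem}

The proof adapts that in \cite{MP}: one solves a monotone sequence of obstacle problems, reads the dual inequality on the limit, and smooths by the method of Greene and Wu. Implication $(1) \Rightarrow (2)$ is elementary and well known, cf. \cite{HL_dir}. The set $Z_X$ is a relative of the core studied by R. Harvey and B. Lawson \cite{HL_geom}, and of the minimal kernel of Z. Slodkowski and G. Tomassini \cite{ST} in complex analysis.

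\begin{remark}\label{rem_leaves}
\emph{If $\di \rho(z) \neq 0$ and $\nabla^2 \rho(z)$ is positive definite on $\ker \di \rho(z)$, then $e^{L\rho}$ is strictly convex near $z$ for large $L$. Hence no strictly convex hypersurface can touch a saddle set from outside, even locally. Therefore, $Z_X$ also stops the foliations by convex level sets used in \cite{UV, SUV1, SUV2}, and any other procedure that peels $X$ at strictly convex points.}
\end{remark}

\subsection*{Simple manifolds}
By Theorem \ref{teo_duality}, Question \ref{que_main} asks whether simplicity implies the Ahlfors property. The advantage of this formulation is its flexibility: a function violating the Ahlfors property need not be smooth, and can be assembled from local pieces by taking maxima. The saddle set in our main result is likewise defined by a maximum of local pieces.

\begin{theorem}\label{teo_main}
Let $(X,g)$ be simple, of dimension $m \ge 3$. Fix a compact set $K \subset \inte X$, $\alpha \in (0,1)$ and $\eta>0$. Then there exist
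$$
u \in C^\infty_c(\inte X \backslash K) \qquad \text{with} \qquad \|u\|_{C^{0,\alpha}(X)} < \eta,
$$
and a non-empty compact set $Z$ with $K \subset Z \subset \inte X$, such that in the metric $e^{2u}g$ the following hold:
\begin{itemize}
\item[$i)$] $X$ is simple;
\item[$ii)$] each point of $Z$ is the midpoint of a non-constant geodesic segment contained in $Z$;
\item[$iii)$] no neighborhood of $Z$ carries a strictly $(m-2)$-plurisubharmonic function.
\end{itemize}
In particular, $Z$ is saddle, and no open set that meets $Z$ satisfies the foliation condition.
\end{theorem}

\begin{remark}
\emph{The restriction $m \ge 3$ is necessary by \cite{BGL}. Also, $C^{0,\alpha}$ cannot be replaced by $C^1$, since a strictly convex function remains such after a $C^1$-small change of the metric. The theorem says nothing against Michel's conjecture itself. It shows that the conjecture cannot be reduced to the foliation condition.}
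\end{remark}

When $X$ is the Euclidean ball, the examples are isotropic media whose sound speed $e^{-u}$ equals $1$ outside a thin shell. They also lead to complete examples.

\begin{corollary}\label{cor_anosov}
For each $m \ge 3$ there is a closed $m$-manifold with Anosov geodesic flow, hence with no conjugate points, whose universal cover carries no strictly convex function.
\end{corollary}

Let us describe the construction when $m=3$. Just below $\partial X$ we place a family of thin lenses, with spacing of order $h$ and radius $\eps h$. Each of them deflects nearly tangential geodesics inwards by an angle of order $h$. The boundary of $Z$ looks like a circus tent with a pole in each lens. Between the poles it fails to be convex because it sags, and at the tips because of the lenses. We must then check that the metric is still simple, and this depends on two choices.
\begin{itemize}
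\item[-] The lenses are scattered so that every geodesic misses most of those it passes by. This prevents trapping, and it is impossible when $m=2$.
\item[-] Their strength varies logarithmically with the distance $s$ from $\partial X$. The curvature they create is then $o(1/s)$, which is too weak to produce conjugate points.
\end{itemize}
The proof of Theorem \ref{teo_main} needs only the elementary half of Theorem \ref{teo_duality}. The other half shows that every counterexample has to contain a non-empty saddle set.

\subsection*{Open problems}
Strictly $m$-plurisubharmonic functions always exist on $X$: just solve $\Delta f = 1$. Thus Theorem \ref{teo_main} leaves only one value of $k$ undecided. Our method does not reach it, see Remark \ref{rem_threshold}, and for surfaces it is the case settled in \cite{BGL}.

\begin{question}
Does every simple $m$-manifold carry a strictly $(m-1)$-plurisubharmonic function? Can a simple manifold contain a closed minimal hypersurface?
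\end{question}

\section{Preliminaries}\label{sec_prelim}

\subsection{Subequations and convex functions}
We write $2$-jets as $(x,r,p,A)$. Let $H$ be a closed set of $2$-jets which is stable under adding non-negative forms to $A$. An upper semicontinuous (USC) function $v$ with values in $[-\infty,+\infty)$ is \emph{$H$-subharmonic} if, whenever a $C^2$ function $\phi$ touches $v$ from above at $x$, the $2$-jet of $\phi$ at $x$ lies in $H$. We shall use the following known facts.

\begin{proposition}[\cite{HL_dir}, Thm. 2.6]\label{prop_basic}
The class of $H$-subharmonic functions is closed under finite maxima and decreasing limits. It also contains the USC regularization of the supremum of any subfamily which is locally uniformly bounded above.
\end{proposition}

A function is \emph{convex} if it is convex along geodesics. Following \cite{GW1}, a continuous function $v$ is \emph{strictly convex} if, for each point $x$ and each smooth $\phi$ defined near $x$, the function $v - \delta \phi$ is convex near $x$ for some $\delta>0$.

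\begin{proposition}\label{prop_convex}
Let $Y$ be a Riemannian manifold without boundary, and let $F$ be as in \eqref{def_F}.
\begin{itemize}
\item[(1)] \emph{(\cite[Thm. 8.2]{HL_restr})} A bounded $F$-subharmonic function on $Y$ is convex, hence continuous.
\item[(2)] \emph{(\cite{GW1, GW2})} If $v \in C(Y)$ is strictly convex and $0< \delta \in C(Y)$, there is a smooth, strictly convex $\bar v$ with $|\bar v - v| < \delta$ on $Y$.
\end{itemize}
\end{proposition}

\subsection{The collar}
Set $\Sigma \doteq \partial X$ and $s \doteq \dist(\cdot, \Sigma)$. For small $s_0>0$, the normal exponential map identifies the collar $\mathcal C \doteq \{s \le s_0\}$ with $\Sigma \times [0,s_0]$. We write its points as $(y,s)$, so that $g = \di s^2 + g_s$. Since $\Sigma$ is strictly convex, we can fix $s_0$ and $\kappa, \Lambda > 0$ in such a way that $\frac12 g_0 \le g_s \le 2g_0$ and
\begin{equation}\label{collar}
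\kappa\big(g - \di s^2\big) \le -\nabla^2 s \le \Lambda \big(g - \di s^2\big) \qquad \text{on } \, \mathcal C.
\end{equation}
We always endow $\Sigma$ with the metric $g_0$, whose distance is denoted by $d$.

\subsection{Conformal changes}
Let $\hat g = e^{2u}g$. Symbols without a hat refer to $g$. The two connections are related by
$$
\hat\nabla_V W = \nabla_V W + \di u(V)W + \di u(W)V - \langle V,W\rangle \nabla u.
$$
Consequently, for each $C^2$ function $w$,
\begin{equation}\label{conf_hess}
\hat \nabla^2 w = \nabla^2 w + \langle \nabla u, \nabla w\rangle g \qquad \text{on } \, \ker \di w.
\end{equation}
We call \emph{ray} a $\hat g$-geodesic parametrized by $g$-arclength. Rays solve
\begin{equation}\label{conf_ray}
\nabla_{\gamma'}\gamma' = \nabla u - \langle \nabla u, \gamma'\rangle \gamma', \qquad \text{so that} \qquad |\nabla_{\gamma'}\gamma'| \le |\nabla u|.
\end{equation}
If $E$ is a $\hat g$-parallel normal field along a ray, then $V = e^uE$ satisfies
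\begin{equation}\label{conf_frame}
\nabla_{\gamma'}V = - \di u(V)\gamma'.
\end{equation}
Finally, for each $2$-plane $\pi$,
\begin{equation}\label{conf_curv}
\big| e^{2u}\widehat{\Sect}(\pi) - \Sect(\pi)\big| \le 2|\nabla^2 u| + |\nabla u|^2.
\end{equation}

\section{Ahlfors property and the foliation condition}\label{sec_duality}

In this section we prove Theorem \ref{teo_duality}. We first relate saddle sets to $\widetilde F$-subharmonic functions. Because of the obstacle, we shall work with
$$
H \doteq \widetilde F \cup \{r \le -1\}.
$$

\begin{lemma}\label{lem_saddle}
Let $Z \subset \inte X$ be compact.
\begin{itemize}
\item[(1)] If $Z$ is saddle, its indicator function $1_Z$ is $\widetilde F$-subharmonic on $\inte X$.
\item[(2)] If $Z = \{v=0\}$ for some $H$-subharmonic function $v \le 0$ on $\inte X$, then $Z$ is saddle.
\item[(3)] If $Z$ is saddle and $U$ satisfies the foliation condition, then $Z \cap U = \emptyset$.
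\end{itemize}
\end{lemma}

\begin{proof}
(1). Let $\phi$ touch $1_Z$ from above at $x$. If $x \notin Z$, then $\phi$ has a local minimum at $x$. If $x \in Z$, then $-\phi_{|Z}$ has a local maximum at $x$. In both cases $\lambda_m(\nabla^2 \phi(x)) \ge 0$.

(2). For $j \ge 1$ the functions $jv$ are $H$-subharmonic. They decrease to the function $v_\infty$ equal to $0$ on $Z$ and to $-\infty$ elsewhere, which is therefore $H$-subharmonic. If $f_{|Z}$ has a local maximum at $z$, then $f(z)-f$ touches $v_\infty$ from above at $z$, with value $0$. Hence $\lambda_m(-\nabla^2 f(z)) \ge 0$.

(3). Let $f$ be given by the foliation condition, and suppose that $Z \cap U \ne \emptyset$. Either $f$ is constantly equal to $\inf_U f$ on $Z \cap U$, or $Z \cap \{f \ge c\}$ is compact and non-empty for some $c$. In both cases $f$ attains its maximum on $Z \cap U$, which is impossible on a saddle set.
\end{proof}

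\begin{proof}[Proof of Theorem \ref{teo_duality}]
We split the argument into four steps.\\[0.2cm]
\noindent\textbf{Step 1: the obstacle problems.}\\[0.2cm]
Define $\beta \doteq (1-s/s_0)_+^2$ and $\tau \doteq \min\{2/s_0^2, 2\kappa/s_0\}$. By \eqref{collar}, on $\{s<s_0\}$ we have
$$
\nabla^2 \beta = \frac{2}{s_0^2}\di s^2 - \frac{2}{s_0}\Big(1-\frac{s}{s_0}\Big)\nabla^2 s \ge \tau \beta g.
$$
At a point where $\beta=0$, a function touching $\beta$ from above has a local minimum. Thus $\beta$ is subharmonic for each of the subequations
$$
F_j \doteq \big\{ \lambda_1(A) \ge \tau r/j \big\}, \qquad j \ge 1.
$$
Let $v_j$ be the supremum of all $F_j$-subharmonic functions $v$ on $\inte X$ with $\beta \le v \le 1$. By Proposition \ref{prop_basic}, the USC regularization of $v_j$ belongs to this class, so it coincides with $v_j$. Since $v_j \ge 0$, it is $F_{j+1}$-subharmonic and $F$-subharmonic. Hence $v_j \le v_{j+1}$, and $v_j$ is convex and continuous by Proposition \ref{prop_convex}. From $\beta \le v_j \le 1$, it extends continuously to $X$ with value $1$ on $\partial X$.\\[0.2cm]
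\noindent\textbf{Step 2: the limit in $j$.}\\[0.2cm]
Let $\phi \in C^2$ touch $v_j$ from below at a point $x$ where $v_j(x)<1$. We claim that
$$
\lambda_1(\nabla^2 \phi(x)) \le \tau/j.
$$
Otherwise, choose $c>0$ and a ball $B$ centered at $x$, both small, and then a small $\delta>0$. The function $\bar\phi \doteq \phi - c \dist(x,\cdot)^2 + \delta$ satisfies $\bar \phi<1$ and $\lambda_1(\nabla^2 \bar \phi) > \tau/j$ on $B$, while $\bar \phi< v_j$ near $\partial B$. Replacing $v_j$ with $\max\{v_j, \bar \phi\}$ on $B$ gives a member of the class in Step 1 that exceeds $v_j$ at $x$, a contradiction.

The claim says that $-v_j$ is subharmonic for
$$
H_j \doteq \big\{\lambda_m(A) \ge -\tau/j\big\} \cup \{r \le -1\}.
$$
The sets $H_j$ decrease to $H$. By Proposition \ref{prop_basic}, the decreasing limit $v \doteq \lim_j (-v_j)$ is $H_j$-subharmonic for each $j$, hence $H$-subharmonic. Set
$$
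Z_X \doteq \{v=0\} = \bigcap_j \{v_j=0\}.
$$
This is a compact subset of $\{s \ge s_0\}$, and it is saddle by (2) in Lemma \ref{lem_saddle}.\\[0.2cm]
\noindent\textbf{Step 3: the potential.}\\[0.2cm]
The function $w \doteq \sum_{j \ge 1} 2^{-j}v_j$ is continuous and convex, $0 \le w \le 1$, and $w>0$ exactly on $U \doteq X \backslash Z_X$. Near a point of $U \cap \inte X$, some $v_j$ is bounded below by a positive constant. There, for each smooth $\phi$ and small $\delta$, the function $v_j - \delta \phi$ is $F$-subharmonic, hence convex. It follows that $w$ is strictly convex on $U \cap \inte X$. By Proposition \ref{prop_convex}, there is a smooth, strictly convex $\bar w$ on this set with $|\bar w - w|< w/2$.

Choose a regularized maximum $\mu : \R^2 \ra \R$. By this we mean a smooth convex function, with non-negative partial derivatives adding up to $1$, such that $\mu(a,b) \ge \max\{a,b\}$ with equality when $|a-b| \ge 1$. Define
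$$
f \doteq \mu(\bar w, 8\beta-4).
$$
Then $f = 8\beta-4$ near $\partial X$, while $f = \bar w$ on $U \cap \{s \ge s_0/2\}$. On $\{0<s<s_0\}$ both arguments of $\mu$ are smooth and strictly convex. Therefore, $f$ extends to a positive, smooth, strictly convex function on $U$. Since $f \ra 0$ at $Z_X$, the sets $\{f \ge c\}$ are compact for $c>0$. Thus $U$ satisfies the foliation condition.\\[0.2cm]
\noindent\textbf{Step 4: conclusion.}\\[0.2cm]
By (3) in Lemma \ref{lem_saddle}, each saddle set is disjoint from $U$, and each open set with the foliation condition is disjoint from $Z_X$. This proves the two maximality statements, as well as $(1) \Leftrightarrow (3)$. If $Z_X \neq \emptyset$, its indicator function violates the Ahlfors property. Conversely, if $v$ violates the Ahlfors property, then (2) in Lemma \ref{lem_saddle} applied to $v - \max_X v$ shows that the maximum points of $v$ form a non-empty saddle set. Hence $(2) \Leftrightarrow (3)$.
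\end{proof}

\section{Scattered nets}\label{sec_nets}

From now on $m \ge 3$, and we set
$$
n \doteq \dim \Sigma = m-1, \qquad k \doteq m-2 = n-1.
$$
Here we select the positions of the lenses. For a random set with spacing $h$, a tube of length $Nh$ and radius $\eps h$ contains about $N\eps^{n-1}$ points on average. We need a set for which this bound holds for all tubes at once.

Our tool is the local lemma of P. Erd\H{o}s and L. Lov\'asz \cite{EL}, in the following form (\cite[Cor. 5.1.2]{AS}). Consider finitely many events of probability at most $q$, each mutually independent of all the others except at most $D$. If $eq(D+1) \le 1$, then with positive probability none of them occurs.

\begin{lemma}\label{lem_net}
There is $C_0 = C_0(n)$ with the following property. For each $\eps \in (0,1/10)$ there exists $N \ge 1$ such that, for all sufficiently small $h>0$, some finite set $P \subset \Sigma$ satisfies:
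\begin{itemize}
\item[$(a)$] distinct points of $P$ are at distance at least $h$, and $d(y,P) \le 5h/2$ for each $y \in \Sigma$;
\item[$(b)$] for each geodesic arc in $\Sigma$ of length at most $2Nh$, at most $C_0N\eps^{n-1}$ points of $P$ lie within distance $2\eps h$ of the arc.
\end{itemize}
\end{lemma}

\begin{proof}
The number $N$ will depend only on $n$ and $\eps$. Once it is fixed, balls of radius $100Nh$ in $\Sigma$, rescaled by $1/h$, converge smoothly to a Euclidean ball as $h \ra 0$, uniformly in their centers. Hence, for small $h$, the constants $c_1,c_2,c_3$ below depend only on $n$.

Let $\{q_i\}$ be a maximal $2h$-separated subset of $\Sigma$, and let $B_i$ be the ball of radius $h/2$ centered at $q_i$. These balls are disjoint. Choose points $p_i \in B_i$ independently, each uniformly distributed with respect to the volume, and set $P \doteq \{p_i\}$. Property $(a)$ always holds.

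Next, fix a maximal $\eps h$-separated set $\mathcal N \subset \Sigma$. Let $\mathcal G$ be the finite family of minimizing arcs, possibly constant, with endpoints in $\mathcal N$ and length at most $3Nh$. For $\ell \in \mathcal G$, let $T_\ell$ be its closed $4\eps h$-neighborhood. Given an arc of length at most $2Nh$, move its endpoints to nearest points of $\mathcal N$. For small $h$, the original arc lies within distance $2\eps h$ of the resulting $\ell \in \mathcal G$. It is therefore enough to bound
$$
Y_\ell \doteq \#(P \cap T_\ell) \qquad \text{for each } \, \ell \in \mathcal G.
$$
The volume of $T_\ell$ is at most $c_1 Nh(\eps h)^{n-1}$. Since the $B_i$ are disjoint, $Y_\ell$ is a sum of independent $\{0,1\}$-valued variables, and
$$
\mathbb E [Y_\ell] \le \nu \doteq c_2N\eps^{n-1}.
$$
Consequently,
$$
\mathbb P(Y_\ell \ge 3\nu) \le e^{-3\nu}\,\mathbb E\big[e^{Y_\ell}\big] \le e^{-3\nu + (e-1)\nu} \le e^{-\nu}.
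$$
The event $\{Y_\ell \ge 3\nu\}$ depends only on those $p_i$ for which $B_i$ meets $T_\ell$. If $T_\ell$ and $T_{\ell'}$ meet the same $B_i$, both endpoints of $\ell'$ lie within $8Nh$ of a given endpoint of $\ell$. This leaves at most $D \doteq c_3(N/\eps)^{2n}$ choices for $\ell'$. We now take $N$ so large that
$$
e \cdot e^{-c_2N\eps^{n-1}}\big(c_3(N/\eps)^{2n}+1\big) \le 1.
$$
The local lemma gives a choice of $P$ with $Y_\ell < 3\nu$ for all $\ell$. This is $(b)$, with $C_0 = 3c_2$.
\end{proof}

\section{The perturbed metrics}\label{sec_metrics}

\subsection{Construction}
Fix a smooth even function $b : \R \ra [0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. Fix also a smooth $\chi : \R \ra [0,1]$, supported in $(5/4,7/4)$ and equal to $1$ near $3/2$. For $\eps \in (0,1/10)$ set
\begin{equation}\label{def_M}
M \doteq (\Lambda+1)(6/\eps)^k.
\end{equation}
Since $n-k=1$, we can and do fix $\eps$ so small that
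\begin{equation}\label{def_eps}
8C_0M\eps^n = 8C_0 6^k(\Lambda+1)\eps \le \kappa/8.
\end{equation}
Let $N$ be given by Lemma \ref{lem_net}. The only parameter left is $h$, which will tend to zero. Hereafter, $C$ and the constants implicit in $O(\cdot)$ may depend on all the previous choices, but not on $h$.

For small $h$, take $P$ as in Lemma \ref{lem_net} and define
\begin{equation}\label{def_u}
\varphi(y) \doteq M\, b\Big(\frac{d(y,P)}{\eps h}\Big), \qquad a(s) \doteq s\,\chi\Big(\frac{\log s}{\log h}\Big), \qquad u(y,s) \doteq a(s)\varphi(y).
\end{equation}
The function $\varphi$ is a sum of bumps with disjoint supports, each constant near its center. Thus it is smooth, and $|\nabla^i \varphi| \le Ch^{-i}$ for $i=0,1,2$. The function $a$ is supported in $[h^{7/4},h^{5/4}]$, and
$$
a' = \chi + \frac{\chi'}{\log h}, \qquad a'' = \frac{1}{s\log h}\Big(\chi' + \frac{\chi''}{\log h}\Big).
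$$
For small $h$, we deduce
\begin{equation}\label{prop_a}
0 \le a \le s, \quad |a'| \le 2, \quad |a''| \le \frac{C}{s|\log h|}, \quad a(s)=s \ \text{ on } \, \big[h^{3/2}/2, 3h^{3/2}\big].
\end{equation}
We extend $u$ by zero to all of $X$, and set $g_h \doteq e^{2u}g$. Hats will refer to $g_h$.

\begin{lemma}\label{lem_u}
For small $h$, the function $u$ is smooth and supported in $\{h^{7/4} \le s \le h^{5/4}\}$. On $\mathcal C$, it satisfies
\begin{equation}\label{est_u}
0 \le u \le Ch^{5/4}, \qquad |\nabla u| \le 2\varphi + Ch^{1/4} \le C, \qquad |\nabla^2 u| + |\nabla u|^2 \le \frac{C}{s|\log h|}.
\end{equation}
\end{lemma}

\begin{proof}
The first two estimates follow from \eqref{prop_a}, since $|a\nabla \varphi| \le Ch^{5/4}h^{-1}$. For the third, we compute
$$
\nabla^2 u = \varphi a'' \di s^2 + \varphi a' \nabla^2 s + a'(\di s \otimes \di \varphi + \di \varphi \otimes \di s) + a \nabla^2 \varphi.
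$$
On the support of $u$ we have $s \le h^{5/4}$, and therefore
$$
s\big(|\nabla^2 u| + |\nabla u|^2\big) \le C\Big(\frac{1}{|\log h|} + s + \frac{s}{h} + \frac{s^2}{h^2}\Big) \le \frac{C}{|\log h|}. \qedhere
$$
\end{proof}

\subsection{Failure of the Ahlfors property}
We define the profile of the tent by $\Theta(0)=0$ and
$$
\Theta'(t) = k t^{1-k}\int_0^t r^{k-1}\big(Mb(r/\eps) - \Lambda - 1\big)\di r,
$$
so that
\begin{equation}\label{ode}
\Theta'' + \frac{k-1}{t}\Theta' = k\big(Mb(t/\eps) - \Lambda - 1\big).
\end{equation}
On $[0,\eps/2]$ we have $\Theta(t) = (M-\Lambda-1)t^2/2$. On $[\eps/2,3]$, by \eqref{def_M},
$$
t^{k-1}\Theta'(t) \ge M(\eps/2)^k - (\Lambda+1)t^k = (\Lambda+1)(3^k-t^k) \ge 0.
$$
Hence $\Theta$ is non-decreasing on $[0,3]$. For $p \in P$ and $d(y,p)<3h$, set
$$
\psi_p(y) \doteq h^2\Theta\big(d(y,p)/h\big), \qquad w_p(y,s) \doteq s - h^{3/2} - \psi_p(y).
$$
These functions are smooth, because $\Theta$ is quadratic near zero, and
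\begin{equation}\label{est_psi}
0 \le \psi_p \le Ch^2, \qquad |\nabla \psi_p| \le Ch, \qquad |\nabla^2 \psi_p| \le C.
\end{equation}
Define $w$ on $\mathcal C$ by
$$
w(y,s) \doteq \max\big\{w_p(y,s) \ : \ p \in P, \ d(y,p)<3h\big\} = s - h^{3/2} - h^2\Theta\big(d(y,P)/h\big).
$$
The equality follows from $(a)$ in Lemma \ref{lem_net} and the monotonicity of $\Theta$, and it shows that $w$ is continuous. The set
$$
Z \doteq X \backslash \big\{x \in \mathcal C \ : \ w(x)<0\big\}
$$
is compact, and for small $h$ it satisfies
\begin{equation}\label{size_Z}
\big\{s \ge 2h^{3/2}\big\} \subset Z \subset \big\{s \ge h^{3/2}\big\}.
\end{equation}

\begin{proposition}\label{prop_saddle}
For small $h$, the set $Z$ and the metric $g_h$ satisfy $ii)$ and $iii)$ of Theorem \ref{teo_main}.
\end{proposition}

\begin{proof}
Let $z = (y,s) \in \partial Z$, let $p \in P$ be nearest to $y$, and set $t \doteq d(y,p)/h \le 5/2$. Then
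\begin{equation}\label{inner}
w_p(z)=0, \qquad \di w_p(z) \neq 0, \qquad \{w_p \ge 0\} \subset Z \quad \text{near } \, z.
\end{equation}
We claim that there is a $k$-plane $W \subset \ker \di w_p(z)$ on which $\hat\nabla^2 w_p$ has positive trace. The sign of the trace is the same for $g$ and $g_h$, so we compute it with $g$.

Choose $g_0$-orthonormal vectors $e_1, \ldots, e_k \in T_y\Sigma$, with $e_1$ radial from $p$ if $y \neq p$. Let $W$ be spanned by the vectors $e_i + \di \psi_p(e_i)\partial_s$, which lie in $\ker \di w_p$. By \eqref{est_psi} and \eqref{size_Z}, they differ from the $e_i$ by $O(h)$, and they are $g$-orthonormal up to $O(h)$. On vectors tangent to $\Sigma$, the Hessians of $\psi_p$ in $X$ and in $\Sigma$ differ by $O(|\nabla \psi_p|) = O(h)$. Moreover, the Hessian of $d(\cdot,p)$ in $\Sigma$ has eigenvalues $(1+O(h^2))/d(y,p)$ in the non-radial directions. Since $\nabla^2 w_p$ is bounded, \eqref{collar} and \eqref{ode} give
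$$
\tr_W \nabla^2 w_p \ge -k\Lambda - \Theta''(t) - \frac{k-1}{t}\Theta'(t) + O(h) = k - k\varphi(y) + O(h).
$$
Here $\Theta'(t)/t$ is read as $\Theta''(0)$ if $t=0$. On the other hand, $u = s\varphi$ near $z$ by \eqref{prop_a}, so at $z$
$$
\nabla u = \varphi(y)\nabla s + O(h^{1/2}), \qquad \nabla w_p = \nabla s + O(h).
$$
Inserting these into \eqref{conf_hess} we obtain, uniformly in $z$,
\begin{equation}\label{strict}
\tr_W \hat \nabla^2 w_p = \tr_W \nabla^2 w_p + k\langle \nabla u, \nabla w_p\rangle \ge k + O(h^{1/2}) > 0,
\end{equation}
as claimed.

Property $ii)$ is obvious at interior points of $Z$. At $z \in \partial Z$, by \eqref{strict} there is $v \in W$ with $\hat \nabla^2 w_p(v,v)>0$. Along the $g_h$-geodesic through $z$ with velocity $v$, the function $w_p$ has a local minimum at $z$, with value zero. By \eqref{inner}, this geodesic lies in $Z$ for small times of both signs.

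To prove $iii)$, let $f$ be $C^2$ near $Z$, and let $z$ be a maximum point of $f_{|Z}$. If $z$ is interior to $Z$, then $\hat\nabla^2 f(z) \le 0$. Otherwise, $z$ is a local maximum of $f$ on $\{w_p \ge 0\}$. By the Lagrange conditions, there is $c \ge 0$ such that, at $z$,
$$
\di f + c\, \di w_p = 0, \qquad \hat \nabla^2 f + c\, \hat\nabla^2 w_p \le 0 \quad \text{on } \, \ker \di w_p.
$$
Thus $\tr_W \hat \nabla^2 f \le 0$ by \eqref{strict}. In neither case is $f$ strictly $k$-plurisubharmonic at $z$.
\end{proof}

\section{Simplicity of the perturbed metrics}\label{sec_simple}

\subsection{Rays in the collar}
Inside a lens, the term $\nabla u$ in \eqref{conf_ray} overcomes the convexity of the level sets of $s$. We now show that convexity prevails on average along every ray.

\begin{lemma}\label{lem_ray}
Let $h$ be small, let $\gamma = (y,\sigma) : [t_1,t_2] \ra \mathcal C$ be a ray of $g_h$, and suppose that $|\sigma'| \le 1/2$ on $[t_1,t_2]$. Then
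\begin{equation}\label{concave}
\sigma'(t_2) - \sigma'(t_1) \le -\frac{\kappa}{4}(t_2-t_1) + Ch.
\end{equation}
\end{lemma}

\begin{proof}
The curve $y$ in $\Sigma$ has speed in $[1/2,2]$. It is the image of $\gamma$ under the fixed smooth projection $\mathcal C \ra \Sigma$, so its covariant acceleration is bounded by $C$ because of \eqref{conf_ray} and \eqref{est_u}.

Let $J \subset [t_1,t_2]$ be an interval of length at most $Nh$, and let $\bar y : J \ra \Sigma$ be the geodesic with the same initial position and velocity as $y_{|J}$. For small $h$, the arc $\bar y$ is minimizing, has length at most $2Nh$, and satisfies
$$
d\big(y(t),\bar y(t)\big) \le Ch^2 \le \eps h \qquad \text{on } \, J.
$$
If $\varphi(y(t)) \neq 0$, then $\bar y(t)$ is within $2\eps h$ of a point of $P$. By $(b)$ in Lemma \ref{lem_net}, at most $C_0N\eps^{n-1}$ points of $P$ occur in this way. Since its speed is at least $1/2$, $\bar y$ spends a time at most $8\eps h$ within $2\eps h$ of each of them. Using \eqref{def_eps},
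$$
\int_J \varphi(y(t))\di t \le M \cdot 8\eps h \cdot C_0N\eps^{n-1} \le \frac{\kappa}{8}Nh.
$$
We cover $[t_1,t_2]$ with at most $1+ (t_2-t_1)/(Nh)$ such intervals. By \eqref{est_u}, for small $h$,
$$
\int_{t_1}^{t_2} |\nabla u|(\gamma(t))\di t \le \Big(\frac{\kappa}{4} + Ch^{1/4}\Big)(t_2-t_1) + Ch \le \frac{\kappa}{2}(t_2-t_1) + Ch.
$$
On the other hand, \eqref{collar} and \eqref{conf_ray} yield
\begin{equation}\label{sigma2}
\sigma'' = \nabla^2 s(\gamma',\gamma') + \langle \nabla s, \nabla_{\gamma'}\gamma'\rangle \le -\frac{3\kappa}{4} + |\nabla u|,
\end{equation}
and \eqref{concave} follows by integration.
\end{proof}

In the next lemma and afterwards, curves defined on $[0,T_j]$, with $T_j \ra T>0$, are compared after an affine reparametrization on $[0,T]$.

\begin{lemma}\label{lem_limit}
Let $h_j \ra 0$, and let $\gamma_j : [0,T_j] \ra X$ be rays of $g_{h_j}$ with $T_j \ra T \in (0,+\infty)$. Then a subsequence converges in $C^1$ to a unit speed $g$-geodesic $\gamma : [0,T] \ra X$. Moreover, $\gamma$ can meet $\partial X$ only at its endpoints, and only transversally.
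\end{lemma}

\begin{proof}
The accelerations are uniformly bounded, so a subsequence converges in $C^1$ to a unit speed curve $\gamma$. Set $\sigma \doteq s \circ \gamma \ge 0$, and suppose that $\sigma(t_0) = \sigma'(t_0) = 0$ for some $t_0 \in [0,T]$. For large $j$, Lemma \ref{lem_ray} applies to $\gamma_j$ on a fixed neighborhood of $t_0$ in $[0,T]$. Passing to the limit in \eqref{concave} and integrating, we get
$$
\sigma(t) \le -\frac{\kappa}{8}(t-t_0)^2 \qquad \text{near } \, t_0,
$$
which is absurd. Thus $\sigma' \neq 0$ at each zero of $\sigma$, and in particular $\sigma>0$ on $(0,T)$. On a compact subinterval of $(0,T)$, the curves $\gamma_j$ eventually avoid $\{s \le h_j^{5/4}\}$, so they are $g$-geodesics there. Hence $\gamma$ is a $g$-geodesic.
\end{proof}

\subsection{Trapping and conjugate points}

\begin{proposition}\label{prop_simple}
If $(X,g)$ is simple, then $(X,g_h)$ is simple for all sufficiently small $h$.
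\end{proposition}

\begin{proof}
The boundary is still strictly convex, since $u=0$ near it.\\[0.2cm]
\noindent\textbf{Step 1: $g_h$ is non-trapping.}\\[0.2cm]
The lengths of $g$-geodesics are bounded by some $L$, for otherwise a limit of them would have infinite length. By Lemma \ref{lem_limit}, for small $h$ no ray has length $L+1$. Hence each maximal ray is a compact arc with endpoints on $\partial X$.

Suppose now, by contradiction, that for a sequence $h_j \ra 0$ there are maximal rays $\gamma_j : [0,T_j] \ra X$ of $g_{h_j} = e^{2u_j}g$ containing a pair of conjugate points. Each $\gamma_j$ meets $\supp u_j$, because $g$ is simple. Up to a subsequence, $T_j \ra T \in [0,L+1]$. If $T>0$, we also assume that $\gamma_j \ra \gamma$ as in Lemma \ref{lem_limit}.\\[0.2cm]
\noindent\textbf{Step 2: a lower bound for the depth.}\\[0.2cm]
Set $\sigma_j \doteq s \circ \gamma_j$. We claim that, for some $c>0$ and all large $j$,
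\begin{equation}\label{depth}
\sigma_j(t) \ge c\, t(T_j-t) \qquad \text{on } \, [0,T_j].
\end{equation}
If $T>0$, this follows from the $C^1$ convergence, since $\gamma$ is transversal to $\partial X$ at both ends and lies in $\inte X$ in between.

If $T=0$, then $\gamma_j$ eventually lies in $\mathcal C$, and $|\sigma_j''| \le C$ by the identity in \eqref{sigma2}. As $\sigma_j$ vanishes at both ends and $\gamma_j$ meets $\supp u_j$,
$$
|\sigma_j'| \le CT_j, \qquad h_j^{7/4} \le \max \sigma_j \le CT_j^2.
$$
The first inequality shows that Lemma \ref{lem_ray} applies on the whole of $[0,T_j]$ for large $j$. The second gives $h_j/T_j \le Ch_j^{1/8} \ra 0$. Using \eqref{concave},
\begin{align*}
T_j\sigma_j(t) &= \int_0^t\!\!\int_t^{T_j} \big(\sigma_j'(t_1) - \sigma_j'(t_2)\big)\di t_2\,\di t_1 \\
&\ge \int_0^t\!\!\int_t^{T_j} \Big(\frac{\kappa}{4}(t_2-t_1) - Ch_j\Big)\di t_2\,\di t_1 = t(T_j-t)\Big(\frac{\kappa}{8}T_j - Ch_j\Big),
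\end{align*}
and \eqref{depth} follows with $c = \kappa/16$.\\[0.2cm]
\noindent\textbf{Step 3: the index form.}\\[0.2cm]
We argue as in the classical Lyapunov type criteria for disconjugacy, cf. \cite[Ch. XI, Sec. 5]{hartman}. Let $E_{j,1}, \ldots, E_{j,n}$ be a frame normal to $\gamma_j$ which is parallel and orthonormal for $g_{h_j}$. The fields $V_{j,i} \doteq e^{u_j}E_{j,i}$ are $g$-orthonormal. Let $R_j(t)$ be the quadratic form on $\R^n$ given by
$$
R_j(t)[\xi] \doteq |\xi|^2 \Sect\Big(\gamma_j' \wedge \sum_i \xi^iV_{j,i}\Big).
$$
It involves only the curvature of $g$, so $|R_j| \le C$.

Take a non-zero Jacobi field vanishing at the two conjugate points, and set it equal to zero outside the interval between them. Write the resulting field as $\sum_i \xi_j^iE_{j,i}$, where $\xi_j \in H^1_0((0,T_j),\R^n)$ is normalized by $\int |\xi_j'|^2 = 1$. Its index form vanishes. Since the arclength element of $g_{h_j}$ is $e^{u_j}\di t$, this means that
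\begin{equation}\label{index}
\int_0^{T_j} e^{-u_j}\Big(|\xi_j'|^2 - R_j[\xi_j] - Q_j[\xi_j]\Big)\di t = 0,
\end{equation}
where, by \eqref{conf_curv} and \eqref{est_u}, the quadratic form $Q_j$ satisfies
$$
\big|Q_j[\xi]\big| \le \frac{C|\xi|^2}{\sigma_j|\log h_j|}.
$$
From the identity
$$
\xi_j(t) = \frac{T_j-t}{T_j}\int_0^t \xi_j' - \frac{t}{T_j}\int_t^{T_j}\xi_j'
$$
and the Cauchy-Schwarz inequality we get $|\xi_j(t)|^2 \le t(T_j-t)/T_j$. Combining this with \eqref{depth},
$$
\int_0^{T_j} \big|Q_j[\xi_j]\big|\di t \le \frac{C}{c|\log h_j|} \ra 0.
$$
As $u_j \ra 0$ uniformly, \eqref{index} implies
\begin{equation}\label{final}
\int_0^{T_j} R_j[\xi_j]\di t \ra 1.
\end{equation}
\noindent\textbf{Step 4: conclusion.}\\[0.2cm]
The integral in \eqref{final} is at most $CT_j^2$, so $T>0$. By \eqref{conf_frame} and \eqref{est_u}, the frames $\{V_{j,i}\}$ are uniformly Lipschitz. They are eventually $g$-parallel on each compact subinterval of $(0,T)$. Along a subsequence, they therefore converge uniformly to a parallel orthonormal frame normal to $\gamma$, and $R_j$ converges uniformly to the curvature form $R$ of $\gamma$ in that frame. We can also assume that $\xi_j \ra \xi$ uniformly and weakly in $H^1_0$. Then
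$$
\int_0^T |\xi'|^2\di t \le 1 = \int_0^T R[\xi]\di t.
$$
Thus $\xi \not\equiv 0$, and the index form of $\gamma$ is not positive definite. By Jacobi's criterion, the $g$-geodesic $\gamma$ contains a pair of conjugate points, against the simplicity of $g$.
\end{proof}

\section{The main theorem and its corollary}

\begin{proof}[Proof of Theorem \ref{teo_main}]
Take $u$ and $Z$ as in Section \ref{sec_metrics}. For small $h$, Lemma \ref{lem_u} and \eqref{size_Z} show that $u \in C^\infty_c(\inte X \backslash K)$, that $Z \neq \emptyset$, and that $K \subset Z \subset \inte X$. Interpolating between the first two estimates in \eqref{est_u},
$$
\|u\|_{C^{0,\alpha}(X)} \le Ch^{5(1-\alpha)/4} < \eta
$$
for small $h$. Property $i)$ is Proposition \ref{prop_simple}, while $ii)$ and $iii)$ are Proposition \ref{prop_saddle}. If $f_{|Z}$ has a local maximum at $z$, then $f$ has non-positive second derivative at $z$ along the segment given by $ii)$. Hence $Z$ is saddle, and the last assertion follows from Theorem \ref{teo_duality}.
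\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_anosov}]
We use the following theorem of D. Chen, A. Erchenko and A. Gogolev \cite[Thm. A]{CEG}. A compact manifold with strictly convex boundary diffeomorphic to a sphere, no conjugate points and hyperbolic (possibly empty) trapped set embeds isometrically into a closed manifold of the same dimension with Anosov geodesic flow. Such a closed manifold has no conjugate points, by \cite{klingenberg}.

Apply this to the metric that Theorem \ref{teo_main} produces from the Euclidean ball. The ball is simply connected, so it lifts isometrically to the universal cover. A strictly convex function on the cover would restrict to one on the ball, which is impossible.
\end{proof}

\begin{remark}\label{rem_threshold}
\emph{To obstruct strictly $k$-plurisubharmonic functions, the lenses in our construction need strength $M \sim \eps^{-k}$, while a geodesic spends a fraction $O(\eps^{m-1})$ of its time in them. Inequality \eqref{def_eps} requires the product of these quantities to be small. This is why the construction works for $k \le m-2$, and why it gives nothing on surfaces.}
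\end{remark}

\end{document}
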